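\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{dsfont}
\usepackage{enumerate}
\usepackage[margin=2.5cm, centering]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}[1]{{\mathds{1}_{{#1}}}}

\theoremstyle{plain}
\newcounter{thm}
\newtheorem{main_theorem}[thm]{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

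\title{Maximal inequalities for $(F_4)$ filtrations on arbitrary index sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the order of the best constant in Cairoli's maximal inequality when the supremum is restricted to an arbitrary set $\Lambda \subset \NN_0^m$. For every $(F_4)$ filtration it is $O((p-1)^{-r})$ as $p \to 1$, where $r$ is an integer determined by the combinatorics of $\Lambda$, and the dyadic product filtration attains this order. When $\Lambda$ comes from an $r$-parameter group of Ricci--Stein dilations with non-negative exponents, we prove the sharp weak type $L (\log L)^{r-1}$ estimate. As applications we obtain the exact growth of the $L^p$ norm of the maximal operator of every translation invariant family of axis-parallel boxes, and Zygmund's conjecture for monomial side lengths in any dimension and any number of parameters.
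\end{abstract}

\maketitle

\section{Introduction}
Fix $m \in \NN$ and a probability space $(\Omega, \calF, \PP)$. An \emph{$m$-parameter filtration} is a family of $\sigma$-fields $(\calF_\lambda : \lambda \in \NN_0^m)$ which increases in each coordinate. We write $\EE_\lambda$ for the conditional expectation given $\calF_\lambda$, and we always assume the condition of Cairoli and Walsh \cite{CW},
\begin{equation}
	\tag{$F_4$}
	\label{eq:F4}
	\EE_\lambda \EE_\mu = \EE_{\lambda \wedge \mu}.
\end{equation}
The basic example is the \emph{dyadic} filtration on $[0,1)^m$, in which $\calF_\lambda$ is generated by the dyadic boxes with sides $2^{-\lambda_1}, \ldots, 2^{-\lambda_m}$. For a non-empty set $\Lambda \subset \NN_0^m$ let
\[
	M_\Lambda f = \sup_{\lambda \in \Lambda} |\EE_\lambda f|.
\]
Cairoli \cite{Cai} showed that $\|M_\Lambda f\|_p \leq (p')^m \|f\|_p$ for $1 < p < \infty$. If $\Lambda$ is a chain, Doob's inequality has $p'$ in place of $(p')^m$. The subject of this article is what happens in between.

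Let us explain where the question comes from. Rzeszut and Trojan \cite{RT} constructed a concrete model for atomic biparameter $(F_4)$ filtrations. Among their motivations they name a martingale version of the theory of Ricci and Stein \cite{RiSt}, which requires going beyond \eqref{eq:F4}; see \cite{StTr} for the case of triangle buildings. The diagonal dilation groups of \cite{RiSt} correspond to restricting an $(F_4)$ filtration to a plane $\Lambda$. Already the restriction of the dyadic filtration to $\{(i, j, i+j)\}$ is a biparameter filtration which fails \eqref{eq:F4}.

For the dyadic filtration the question goes back to Zygmund. The strong maximal operator in $\RR^m$ is of weak type $L(\log L)^{m-1}$ \cite{JMZ}, and he conjectured that boxes whose sides are non-decreasing functions of $r$ parameters give weak type $L (\log L)^{r-1}$. C\'ordoba \cite{Cor} proved this for the sides $(s, t, \phi(s,t))$. Soria \cite{Sor} disproved the general statement; see also \cite{Rey}. In the plane, Stokolos \cite{Sto} showed that a translation invariant family of dyadic shapes is either of weak type $(1,1)$ or no better than the family of all rectangles. The closest earlier work is the recent paper of Martikainen \cite{Mar}, which settles the conjecture for the sides $(s_1, \ldots, s_{m-1}, \phi(s_1, \ldots, s_{m-1}))$. Its main step is the bound $C (p')^{m-1}$ for families of pairwise incomparable dyadic boxes, which Rey had obtained for $m = 2$. The theorems of C\'ordoba and Martikainen save one logarithm. We determine how many powers of $p'$ can be saved for an arbitrary $\Lambda$.

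A \emph{$k$-grid}, $k \geq 1$, is obtained by partitioning each coordinate axis of $\RR^m$ into at most $k$ intervals, of any lengths. Its \emph{cells} are the products of these intervals. We number the intervals from left to right starting at $0$, so that cells are elements of $\NN_0^m$, ordered coordinatewise. For a non-empty $\Lambda \subset \RR^m$ we define
\begin{align*}
	N_\Lambda(k) &= \text{the largest number of cells of a $k$-grid which meet $\Lambda$}, \\
	W_\Lambda(k) &= \text{the largest number of pairwise incomparable cells of a $k$-grid which meet $\Lambda$}.
\end{align*}
We say that $\Lambda$ \emph{fills} a set $S \subset \{1, \ldots, m\}$ \emph{at order $t$} if each axis in $S$ can be partitioned into $t$ intervals so that the projection of $\Lambda$ to $\RR^S$ meets all $t^{|S|}$ cells. The \emph{grid dimension} $\dim \Lambda$ is the largest size of a set which is filled at every order.

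\begin{main_theorem}
	\label{thm:1}
	Let $\Lambda \subset \NN_0^m$ and $r = \dim \Lambda$.
	\begin{enumerate}[(i)]
		\item There is $C$, depending only on $m$, such that for every $(F_4)$ filtration, $f \in L^1$, $t > 0$ and $1 < p < \infty$,
		\begin{gather}
			\label{eq:strong}
			\EE\big(M_\Lambda f ;\, M_\Lambda f > t\big) \leq C\, \EE\Big(|f|\, N_\Lambda\Big(1 + \log^+ \frac{|f|}{t}\Big)\Big), \\
			\label{eq:Lp}
			\|M_\Lambda f\|_p \leq C N_\Lambda(p') \|f\|_p.
		\end{gather}
		\item For the dyadic filtration, $\|M_\Lambda\|_{L^p \to L^p} \geq 8^{-m} N_\Lambda(p')$.
		\item There is $C_\Lambda$ such that $k^r \leq N_\Lambda(k) \leq C_\Lambda k^r$ for all $k \in \NN$.
	\end{enumerate}
	In particular, $M_\Lambda$ maps $L (\log L)^r$ into $L^1$, and for the dyadic filtration $\|M_\Lambda\|_{L^p \to L^p} \simeq (p')^r$.
\end{main_theorem}

Thus only integer powers of $p'$ occur. It is observed in \cite{RT} that tensor products of one parameter filtrations are not a universal model for \eqref{eq:F4}. Theorem \ref{thm:1} shows that for these maximal inequalities the dyadic product is nevertheless extremal, on every index set.

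For the weak type a further logarithm can often be saved. We prove one general estimate, and a sharp estimate for Ricci--Stein dilations.

\begin{main_theorem}
	\label{thm:2}
	There is $C$, depending only on $m$, such that for every $\Lambda \subset \NN_0^m$, every $(F_4)$ filtration, $f \in L^1$ and $t > 0$,
	\[
		\PP\big(M_\Lambda f > t\big) \leq C\, \EE\Big(\frac{|f|}{t}\, W_\Lambda\Big(1 + \log^+ \frac{|f|}{t}\Big)\Big).
	\]
\end{main_theorem}

\begin{main_theorem}
	\label{thm:3}
	Let $H \subset \RR^m$ be an $r$-dimensional affine subspace parallel to a vector with positive coordinates, and let $\Lambda = \lfloor H \rfloor \cap \NN_0^m$. There is $C$, depending only on $m$ and the direction of $H$, such that for every $(F_4)$ filtration, $f \in L^1$ and $t > 0$,
	\begin{equation}
		\label{eq:weak}
		\PP\big(M_\Lambda f > t\big) \leq C\, \EE\Big(\frac{|f|}{t} \Big(1 + \log^+ \frac{|f|}{t}\Big)^{r-1}\Big).
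	\end{equation}
	For the dyadic filtration the exponent $r-1$ cannot be lowered.
\end{main_theorem}

The filtration need not be regular or atomic. In Section \ref{sec:5} we transfer the theorems to $\RR^m$. There Theorem \ref{thm:3} becomes Zygmund's conjecture for monomial side lengths, while the two results of \cite{Mar} quoted above follow from Theorem \ref{thm:2} and the proof of Theorem \ref{thm:1}.

The three upper bounds share one scheme. After linearizing the maximal function, we attach a random label to each index. We show that, under the measure $f \, {\rm d}\PP$, two indices with the same label overlap on average no more than they do under $\PP$. The Cauchy--Schwarz inequality then bounds the maximal function by the number of labels. The use of $L^2$ overlaps is in the spirit of C\'ordoba and Fefferman \cite{CF}. The labels in Theorem \ref{thm:3} were suggested by the greedy algorithm for submodular functions \cite{Edm}, and they are built from what information theory calls causally conditioned densities. Part (iii) of Theorem \ref{thm:1} adapts the block argument of Marcus and Tardos \cite{MT}, which Klazar and Marcus \cite{KM} used for $r = m-1$.

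We do not determine the weak type of every $\Lambda$. For the dyadic filtration, the infimum of the powers of the logarithm admissible in \eqref{eq:weak} lies between $\dim \Lambda - 1$ and $\dim \Lambda$; see \eqref{eq:strong} and Remark \ref{rem:sharp}.
\begin{question}
	Is this infimum always an integer?
\end{question}

\subsection*{Notation}
We write $\NN_0 = \NN \cup \{0\}$, $p' = p/(p-1)$ and $\one = (1, \ldots, 1)$, and $e_1, \ldots, e_m$ is the standard basis. The symbols $\leq$, $\wedge$, $\vee$ and $\lfloor \cdot \rfloor$ act coordinatewise. We abbreviate $f_\lambda = \EE_\lambda f$ and $\EE(f; A) = \EE(f \ind{A})$, and similarly for conditional expectations. Constants $C$ may change from line to line.

\section{One parameter case}
\label{sec:2}
We need two facts about a single filtration $(\calA_j : 0 \leq j \leq L)$. Let $f$ be a positive function, bounded above and away from zero, and in this section let $f_j = \EE(f \mid \calA_j)$. The first fact is Ville's inequality for likelihood ratios.

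\begin{lemma}
	\label{lem:ville}
	If $(g_j)$ is a positive martingale and $u > 0$, then
	\[
		\EE\Big(f ;\, \max_j \frac{g_j / g_0}{f_j / f_0} > u \Bigm| \calA_0\Big) \leq \frac{f_0}{u}.
	\]
\end{lemma}
\begin{proof}
	Let $\tau$ be the first time the quotient exceeds $u$. The left-hand side equals $\EE(f_\tau; \tau \leq L \mid \calA_0)$, and $f_\tau \leq u^{-1} f_0 g_\tau / g_0$ on $\{\tau \leq L\}$. Apply optional stopping to $(g_j)$.
\end{proof}

Set $\kappa = 1/(4m)$. Let $\tau_1$ be the first $j$ with $f_j \geq \kappa$, and let $\tau_{i+1}$ be the first $j > \tau_i$ with $f_j / f_{\tau_i} \notin [\frac12, 2]$. A time which does not exist is infinite. Let $J$ be the number of finite $\tau_i$. These times cut $\{0, \ldots, L\}$ into at most $1 + J$ random intervals, and
\begin{equation}
	\label{eq:flat}
	f_{j'} \leq 4 f_j \qquad \text{if $j$ and $j'$ lie in the same interval and } f_j \geq \kappa.
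\end{equation}

\begin{lemma}
	\label{lem:cuts}
	Let $\psi : [1, \infty) \to [1, \infty)$ be non-decreasing and such that
	\begin{equation}
		\label{eq:doubling}
		\psi(x k) \leq (4x)^m \psi(k) \qquad \text{for all } x, k \geq 1.
	\end{equation}
	Then $\EE\big(f \psi(1 + J)\big) \leq C\, \EE\big(f \psi(1 + \log^+ f)\big)$, where $C$ depends only on $m$.
\end{lemma}
\begin{proof}
	Let $\vartheta = 2\sqrt{2}/3 < 1$. For $x \notin [\frac12, 2]$ we have $\sqrt{x} \leq \vartheta (1+x)/2$. Take $x = f_{\tau_{i+1}} / f_{\tau_i}$. Optional stopping and induction give
	\[
		\EE\big(\sqrt{f_{\tau_i}} ;\, J \geq i\big) \leq \vartheta^{i-1} \EE\big(\sqrt{f_{\tau_1}} ;\, J \geq 1\big) \leq \vartheta^{i-1} \kappa^{-1/2} \EE f.
	\]
	Conditioning on $\calA_{\tau_i}$ and using $\min\{a, b\} \leq \sqrt{ab}$, we obtain for $i \geq 1$
	\[
		\EE\big(f ;\, J \geq i,\ f \leq \vartheta^{-i}\big) \leq \EE\big(\min\{f_{\tau_i}, \vartheta^{-i}\} ;\, J \geq i\big) \leq C \vartheta^{i/2} \EE f.
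	\]
	By \eqref{eq:doubling}, the event $\{f \leq \vartheta^{-J}\}$ therefore contributes at most $C \psi(1) \EE f$. On its complement $J \leq C \log^+ f$, and we use \eqref{eq:doubling} once more.
\end{proof}

Both $N_\Lambda$ and $W_\Lambda$ satisfy \eqref{eq:doubling}. Indeed, for integers $j$ and $k$, merging groups of $j$ consecutive intervals turns a $jk$-grid into a $k$-grid. On each of the $j^m$ residue classes of cells modulo $j$, the merging map is injective and sends incomparable cells to incomparable cells. So $\psi(jk) \leq j^m \psi(k)$ for both functions. Since $\psi(k) = \psi(\lfloor k \rfloor)$, \eqref{eq:doubling} follows.

\section{Multiparameter case}
\label{sec:3}
In this section we prove Theorems \ref{thm:1} and \ref{thm:2}. In \eqref{eq:strong} and in Theorem \ref{thm:2} we may take $t = 1$. By monotone convergence we may also assume that $\Lambda \subset \{0, \ldots, L\}^m$ and that $f$ is non-negative and bounded. Adding a constant which is later sent to zero, we assume that $f$ is bounded away from zero; note that $N_\Lambda$ and $W_\Lambda$ are right-continuous.

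Let $\calF^l_j$ be the $\sigma$-field whose index has $l$-th coordinate $j$ and all other coordinates $L$, and let $\EE^l_j$ be its conditional expectation. By \eqref{eq:F4} these operators commute, and $\EE_\lambda = \EE^m_{\lambda_m} \cdots \EE^1_{\lambda_1}$. We use Cairoli's inequality in its dual form: for $a_\lambda \geq 0$ and $1 < q < \infty$,
\begin{equation}
	\label{eq:dual}
	\Big\| \sum_\lambda \EE_\lambda a_\lambda \Big\|_q \leq q^m \Big\| \sum_\lambda a_\lambda \Big\|_q.
\end{equation}

Cut the $l$-th axis as in Section \ref{sec:2}, using the martingale $(\EE^l_j f : 0 \leq j \leq L)$. We obtain a random $(1+J)$-grid, where $J$ is now the largest of the $m$ numbers of cuts. Let $c(\lambda)$ be the random cell containing $\lambda$. Lemma \ref{lem:cuts}, applied in each direction, gives
\begin{equation}
	\label{eq:count}
	\EE\big(f \psi(1 + J)\big) \leq C\, \EE\big(f \psi(1 + \log^+ f)\big) \qquad \text{for } \psi = N_\Lambda \text{ and } \psi = W_\Lambda.
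\end{equation}
The event $\{c(\mu) = c(\lambda)\}$ is in general not $\calF_{\lambda \vee \mu}$-measurable, because the cuts on one axis use all the information from the other axes. The next proposition deals with this difficulty.

\begin{prop}
	\label{prop:key}
	For each $\lambda \in \Lambda$ there is an event $G_\lambda$ such that $\EE_\lambda(f; G_\lambda) \geq \frac12 f_\lambda$, and for every $\mu$ with $\lambda \leq \mu \leq L \one$,
	\begin{equation}
		\label{eq:key}
		\EE_\mu\big(f ;\, G_\lambda \cap \{c(\mu) = c(\lambda)\}\big) \leq (16m)^m f_\lambda \qquad \text{on } \{f_\lambda > 1\}.
	\end{equation}
\end{prop}
\begin{proof}
	Put $f^{(0)} = f$ and $f^{(l)} = \EE^l_{\lambda_l} f^{(l-1)}$, so that $f^{(m)} = f_\lambda$. Let $G_\lambda$ be the event that for every $l$,
	\begin{equation}
		\label{eq:good}
		\EE^l_{\lambda_l} f \geq \kappa f_\lambda,
		\qquad \text{and} \qquad
		\frac{\EE^l_j f^{(l-1)}}{f^{(l)}} \leq \frac{1}{\kappa} \cdot \frac{\EE^l_j f}{\EE^l_{\lambda_l} f}
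		\quad \text{for } \lambda_l \leq j \leq L.
	\end{equation}
	If $B$ is the event that one specified condition among these $2m$ fails, then $\EE_\lambda(f; B) \leq \kappa f_\lambda$. For the first condition this follows by conditioning on $\calF^l_{\lambda_l}$. For the second it follows from Lemma \ref{lem:ville} for the filtration $(\calF^l_j : \lambda_l \leq j \leq L)$. As $2m\kappa = \frac12$, the first assertion holds.

	Suppose that $G_\lambda$ occurs, $f_\lambda > 1$ and $c(\mu) = c(\lambda)$. Then $\EE^l_{\lambda_l} f \geq \kappa$, so $\EE^l_{\mu_l} f \leq 4 \EE^l_{\lambda_l} f$ by \eqref{eq:flat}. Hence, by \eqref{eq:good}, all the indicators
	\[
		\chi_l = \mathds{1}\big\{\EE^l_{\mu_l} f^{(l-1)} \leq 16 m f^{(l)}\big\}, \qquad 1 \leq l \leq m,
	\]
	are equal to one. The function $\chi_l$ is $\calF^l_{\mu_l}$-measurable. Since the conditional expectations commute, it is also measurable with respect to $\calF^i_{\lambda_i} \subset \calF^i_{\mu_i}$ for every $i < l$. Therefore
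	\[
		\EE^l_{\mu_l}\big(f^{(l-1)} \chi_l \cdots \chi_m\big) = \chi_l \cdots \chi_m\, \EE^l_{\mu_l} f^{(l-1)} \leq 16 m\, f^{(l)} \chi_{l+1} \cdots \chi_m.
	\]
	Applying this for $l = 1, \ldots, m$ in turn, we get $\EE_\mu(f \chi_1 \cdots \chi_m) \leq (16m)^m f_\lambda$.
\end{proof}

Partition $U = \{M_\Lambda f > 1\}$ into sets $U_\lambda$, $\lambda \in \Lambda$, such that $M_\Lambda f = f_\lambda$ on $U_\lambda$. Put $b_\lambda = \EE_\lambda \ind{U_\lambda}$. This function vanishes outside $\{f_\lambda > 1\}$.

\begin{proof}[Proof of Theorem \ref{thm:1}(i)]
	Let $I = \EE(M_\Lambda f; U)$. By Proposition \ref{prop:key},
	\[
		I = \sum_\lambda \EE(f_\lambda b_\lambda) \leq 2\, \EE\Big(f \sum_\lambda b_\lambda \ind{G_\lambda}\Big).
	\]
	At each point of $\Omega$ the indices occupy at most $N_\Lambda(1+J)$ cells. We apply the Cauchy--Schwarz inequality to the sum over the cells and then to the expectation, and obtain
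	\[
		I^2 \leq 4\, \EE\big(f N_\Lambda(1+J)\big) \sum_{\lambda, \lambda'} \EE\big(f b_\lambda b_{\lambda'} ;\, G_\lambda \cap G_{\lambda'} \cap \{c(\lambda) = c(\lambda')\}\big).
	\]
	Let $\mu = \lambda \vee \lambda'$. The product $b_\lambda b_{\lambda'}$ is $\calF_\mu$-measurable, and a cell containing $\lambda$ and $\lambda'$ contains $\mu$. So we can use \eqref{eq:key} both for $\lambda$ and for $\lambda'$. Together with \eqref{eq:dual}, this bounds the double sum by
	\[
		C \sum_{\lambda, \lambda'} \EE\big(b_\lambda b_{\lambda'} \min\{f_\lambda, f_{\lambda'}\}\big)
		\leq C \Big\| \sum_\lambda \EE_\lambda\big(\sqrt{f_\lambda}\, \ind{U_\lambda}\big) \Big\|_2^2 \leq C I.
	\]
	Since $I$ is finite, \eqref{eq:strong} follows from \eqref{eq:count}.

	To deduce \eqref{eq:Lp}, let $f \geq 0$ and $\tilde{f} = f \ind{\{f > t/2\}}$. On $\{M_\Lambda f > t\}$ we have $M_\Lambda \tilde{f} \geq \frac12 M_\Lambda f > t/2$. Hence
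	\[
		\EE\big(M_\Lambda f ;\, M_\Lambda f > t\big) \leq C\, \EE\big(f N_\Lambda(1 + \log (2f/t)) ;\, f > t/2\big).
	\]
	We integrate against $(p-1) t^{p-2}\, {\rm d} t$ and substitute $t = 2 f e^{-u/(p-1)}$. By \eqref{eq:doubling},
	\[
		\|M_\Lambda f\|_p^p \leq C\, 2^{p} \|f\|_p^p \int_0^\infty e^{-u} N_\Lambda\big((1+u) p'\big)\, {\rm d} u \leq C\, 2^{p} N_\Lambda(p') \|f\|_p^p.
	\]
	As $N_\Lambda \geq 1$, this implies \eqref{eq:Lp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
	This time we start from
	\[
		\PP(U) = \sum_\lambda \EE b_\lambda \leq 2\, \EE\Big(f \sum_\lambda \frac{b_\lambda}{f_\lambda} \ind{G_\lambda}\Big).
	\]
	By Dilworth's theorem \cite{Dil}, a finite partially ordered set whose antichains have at most $W$ elements is a union of $W$ chains. So at each point of $\Omega$ the occupied cells split into at most $W_\Lambda(1+J)$ chains. The Cauchy--Schwarz inequality over these chains, and symmetry in $\lambda$ and $\lambda'$, give
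	\[
		\PP(U)^2 \leq 8\, \EE\big(f W_\Lambda(1+J)\big) \sum_{\lambda, \lambda'} \EE\Big(f \frac{b_\lambda b_{\lambda'}}{f_\lambda f_{\lambda'}} ;\, G_\lambda \cap \{c(\lambda') \leq c(\lambda)\}\Big).
	\]
	If $c(\lambda') \leq c(\lambda)$, then $c(\lambda \vee \lambda') = c(\lambda)$. Moreover, $f_{\lambda'} > 1$ where $b_{\lambda'} > 0$. By \eqref{eq:key} and \eqref{eq:dual}, the double sum is at most $C \|\sum_\lambda b_\lambda\|_2^2 \leq C \PP(U)$. It remains to apply \eqref{eq:count}.
\end{proof}

\begin{remark}
	\label{rem:random}
	The index set may be random, provided that $\{\omega : \lambda \in \Lambda(\omega)\} \in \calF_\lambda$ for each $\lambda$. Then $b_\lambda$ vanishes outside this event, and both proofs apply with $\sup_\omega N_{\Lambda(\omega)}$ and $\sup_\omega W_{\Lambda(\omega)}$. An antichain meets at most one cell on each diagonal $c + \ZZ \one$, so it has $N_\Lambda(k) \leq m k^{m-1}$. Thus \eqref{eq:Lp} contains the bound $C (p')^{m-1}$ of \cite{Mar} for incomparable families, and extends it to all $(F_4)$ filtrations.
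\end{remark}

The lower bound comes from the usual Riesz products.

\begin{proof}[Proof of Theorem \ref{thm:1}(ii)]
	Choose a $k$-grid in which $\Lambda$ meets $N_\Lambda(k)$ cells. On the $l$-th axis, let $0 = n^l_0 < n^l_1 < \ldots$ be the smallest elements of the intervals into which the grid divides $\NN_0$, and number the intervals accordingly. Let $\varepsilon^l_j$ be the Rademacher function of the $l$-th variable which first becomes measurable at level $n^l_j$. Put
	\[
		f = \prod_{l=1}^m \prod_{j \geq 1} \big(1 + \varepsilon^l_j\big), \qquad \text{so that} \qquad \EE f = 1, \quad 0 \leq f \leq 2^{mk}.
	\]
	For a cell $c$, let $B_c$ be the event that, for every $l$, we have $\varepsilon^l_j = 1$ for $1 \leq j \leq c_l$, and $\varepsilon^l_{c_l+1} = -1$ if this function is defined. These events are disjoint. Writing $|c| = c_1 + \ldots + c_m$, we have
	\begin{equation}
		\label{eq:riesz}
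		\PP(B_c) \geq 2^{-|c|-m}, \qquad \text{and} \qquad M_\Lambda f \geq 2^{|c|} \text{ on } B_c \text{ if $c$ meets $\Lambda$}.
	\end{equation}
	Hence $\|M_\Lambda f\|_p^p \geq 2^{-m} N_\Lambda(k)$. For $k = p'$ we have $\|f\|_p^p \leq 2^{mk(p-1)} = 2^{mp}$. So the norm of $M_\Lambda$ is at least $4^{-m} N_\Lambda(p')^{1/p}$. Finally, $N_\Lambda(p')^{1/p'} \leq (p')^{m/p'} \leq 2^m$.
\end{proof}

\begin{remark}
	\label{rem:sharp}
	At least $N_\Lambda(k)/(mk)$ of the occupied cells have a common value $|c| = j$. By \eqref{eq:riesz},
	\[
		\PP\big(M_\Lambda f > 2^{j-1}\big) \geq 2^{-j-m} N_\Lambda(k)/(mk).
	\]
	So \eqref{eq:weak} can hold for the dyadic filtration with an exponent $\alpha \geq 0$ in place of $r-1$ only if $N_\Lambda(k) \leq C k^{\alpha+1}$. This forces $\alpha \geq \dim \Lambda - 1$.
\end{remark}

The lower bound in Theorem \ref{thm:1}(iii) is immediate from the definitions. For the upper bound, choose $t \geq 2$ so that $\Lambda$ fills no set of $r+1$ coordinates at order $t$. The set of occupied cells of any grid inherits this property. It is therefore enough to prove the following lemma.

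\begin{lemma}
	If $\Gamma \subset \{0, \ldots, k-1\}^m$ fills no set of $r+1$ coordinates at order $t$, then $|\Gamma| \leq C k^r$, where $C$ depends only on $m$, $r$ and $t$.
\end{lemma}
\begin{proof}
	We use induction on $r$. If $r = 0$, each coordinate takes fewer than $t$ values on $\Gamma$. The case $r \geq m$ is trivial, so let $1 \leq r < m$. Let $F(k)$ be the largest possible size of $\Gamma$, and put $B = 2t^m$. It suffices to consider $k$ which are powers of $B$.

	Divide the cube into blocks of side $B$. The set of occupied blocks satisfies the hypothesis, so there are at most $F(k/B)$ of them. Call a block \emph{wide in direction $l$} if the $l$-th coordinate takes at least $t$ values on the points of $\Gamma$ in it. A block which is wide in no direction contains at most $t^m$ points of $\Gamma$.

	To count the wide blocks, fix $l$, one of the $k/B$ layers of blocks perpendicular to the $l$-th axis, and a set $T$ of $t$ values of the $l$-th coordinate in this layer. Consider the blocks of the layer in which $\Gamma$ takes all the values in $T$. Their positions form a set $\Gamma' \subset \{0, \ldots, k/B - 1\}^{m-1}$. If $\Gamma'$ filled a set $S$ of $r$ coordinates at order $t$, then, separating the elements of $T$ on the $l$-th axis, we would see that $\Gamma$ fills $S \cup \{l\}$ at order $t$. So $|\Gamma'| \leq C k^{r-1}$ by the inductive hypothesis. There are $m (k/B) \binom{B}{t}$ choices of $l$, the layer and $T$, and each block contains at most $B^m$ points. Hence
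	\[
		F(k) \leq t^m F(k/B) + C k^r.
	\]
	Since $t^m B^{-r} \leq \frac12$, the quotient $F(k)/k^r$ stays bounded.
\end{proof}

\section{Ricci--Stein dilations}
\label{sec:4}
This section is devoted to Theorem \ref{thm:3}. Sharpness follows from Remark \ref{rem:sharp}. Indeed, $H \cap [0,\infty)^m$ contains arbitrarily large $r$-dimensional balls, and $H$ projects bijectively onto some $\RR^S$ with $|S| = r$. So the projection of $\Lambda$ contains arbitrarily large lattice cubes, and $\dim \Lambda \geq r$.

For the upper bound we make the reductions of Section \ref{sec:3}, replacing $\Lambda$ by a finite subset of $\{0, \ldots, L\}^m$. By Jensen's inequality we may also assume that $f = f_{L\one}$. Let
\[
	U = \big\{1 < f_\lambda \leq 2 \text{ for some } \lambda \in \Lambda\big\}.
\]
It is enough to prove that
\begin{equation}
	\label{eq:goal}
	\PP(U) \leq C\, \EE\big(f (1 + \log^+ f)^{r-1}\big),
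\end{equation}
since we can then sum the estimates for $2^{-j} f$, $j \in \NN_0$. Partition $U$ into sets $U_\lambda \subset \{1 < f_\lambda \leq 2\}$, and put $b_\lambda = \EE_\lambda \ind{U_\lambda}$ and $h = \sum_\lambda b_\lambda$. Then $1 < f_\lambda \leq 2$ where $b_\lambda > 0$, and by \eqref{eq:dual},
\begin{equation}
	\label{eq:moments}
	\EE h^q \leq q^{mq}\, \PP(U), \qquad q \in \NN.
\end{equation}

A \emph{path} is a sequence in $\{0, \ldots, L\}^m$ whose steps have the form $\pi \to \pi + e_l$. We say that such a step crosses the \emph{wall} $(l, \pi_l + 1)$. The $\sigma$-fields along a path form a one parameter filtration.

\begin{lemma}
	\label{lem:path}
	Assign to each step $\pi \to \pi + e_l$ of a path either the factor $1$, or a factor $f_{\mu + e_l}/f_\mu$ with $\mu \leq \pi$ and $\mu_l = \pi_l$. Then the partial products form a martingale along the path, starting from $1$.
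\end{lemma}
\begin{proof}
	The factor $f_{\mu + e_l}/f_\mu$ is $\calF_{\pi + e_l}$-measurable, $f_\mu$ is $\calF_\pi$-measurable, and $\EE_\pi f_{\mu + e_l} = f_\mu$ by \eqref{eq:F4}.
\end{proof}

Let $a \in (0, \infty)^m$ be parallel to $H$. For each $\lambda \in \Lambda$ fix $v(\lambda) \in H$ with $\lfloor v(\lambda) \rfloor = \lambda$. The \emph{$\lambda$-time} of the wall $(l, j)$ is $(j - v_l(\lambda))/a_l$; it is positive exactly when $j > \lambda_l$. The \emph{$\lambda$-path} goes from $\lambda$ to $L \one$ and crosses the walls in the order of their $\lambda$-times, with ties resolved by increasing $l$. For $s \geq 0$, let $\lambda(s)$ be its position after it has crossed the walls with $\lambda$-time at most $s$. For $s \in \RR$ we define
\[
	X^\lambda_l(s) = \sum \log \frac{f_{\pi + e_l}}{f_\pi},
\]
where the sum runs over the steps $\pi \to \pi + e_l$ of the $\lambda$-path in direction $l$ with $\lambda$-time at most $s$. Thus $X^\lambda_l(s) = 0$ for $s \leq 0$, and $X^\lambda_l(s)$ is $\calF_{\lambda(s)}$-measurable for $s \geq 0$. We write $X^\lambda_A(s) = \sum_{l \in A} X^\lambda_l(s)$, and we omit $s$ when $s = \infty$. By telescoping,
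\begin{equation}
	\label{eq:tele}
	f = f_\lambda \exp\big(X^\lambda_1 + \ldots + X^\lambda_m\big).
\end{equation}

For a pair $\lambda, \lambda' \in \Lambda$ we set
\[
	w_l = w_l(\lambda, \lambda') = \big(v_l(\lambda') - v_l(\lambda)\big)/a_l.
\]
The $\lambda$-time of a wall $(l,j)$ equals its $\lambda'$-time plus $w_l$. In particular, it is at most $w_l$ exactly when $j \leq \lambda'_l$. All the vectors $w$ lie in the $r$-dimensional linear space
\[
	V = \big\{\big((v'_l - v_l)/a_l : 1 \leq l \leq m\big) : v, v' \in H\big\},
\]
which contains $\one$. From now on constants may depend on $V$.

Let $A$ be a non-empty proper subset of $\{1, \ldots, m\}$. We call the triple $(\lambda, \lambda', A)$ \emph{admissible} if $\theta = \min_{l \in A} w_l$ is positive and $w_l < \theta$ for all $l \notin A$. For such a triple the factors of the two paths can be combined.

\begin{lemma}
	\label{lem:mix}
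	Let $(\lambda, \lambda', A)$ be admissible. For every non-negative $\calF_{\lambda(\theta) \vee \lambda'}$-measurable function $g$,
	\[
		\EE\big(g \exp\big(X^\lambda_{A^c} + X^{\lambda'}_A\big)\big) = \EE\big(g \exp X^\lambda_{A^c}\big).
	\]
\end{lemma}
\begin{proof}
	The index $\lambda(\theta) \vee \lambda'$ agrees with $\lambda'$ on $A$ and with $\lambda(\theta)$ on $A^c$. Define the \emph{merged time} of a wall $(l,j)$ to be its $\lambda'$-time if $l \in A$, and its $\lambda$-time minus $\theta$ if $l \notin A$. Consider the path from $\lambda(\theta) \vee \lambda'$ to $L\one$ which crosses the walls with positive merged time in the order of these times. Ties are resolved by taking directions in $A$ first, and then by increasing $l$. To a wall with $l \in A$ we assign its factor on the $\lambda'$-path, and to a wall with $l \notin A$ its factor on the $\lambda$-path.

	We check the hypothesis of Lemma \ref{lem:path}. Within each of the two classes of walls the order has not changed. Take a wall with direction in $A$ and merged time $s$. A wall $(l,j)$ with $l \notin A$ and $\lambda'$-time at most $s$ has merged time at most $s + w_l - \theta < s$, so it has already been crossed. Now take a wall with direction outside $A$ and merged time $s$. A wall $(l,j)$ with $l \in A$ and $\lambda$-time at most $s + \theta$ has merged time at most $s + \theta - w_l \leq s$, so it too has been crossed.

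	Hence $\exp(X^\lambda_{A^c} - X^\lambda_{A^c}(\theta) + X^{\lambda'}_A)$ has conditional expectation $1$ given $\calF_{\lambda(\theta) \vee \lambda'}$. The same is true without $X^{\lambda'}_A$. So both sides of the identity are equal to $\EE(g \exp X^\lambda_{A^c}(\theta))$.
\end{proof}

We can now define the labels. Let $\xi_\lambda$ be the orthogonal projection of $(X^\lambda_1, \ldots, X^\lambda_m)$ onto the $(r-1)$-dimensional space $V_0 = V \cap \one^\perp$. In this section let
\[
	G_\lambda = \big\{X^\lambda_l(s) \geq -\log (2m) \text{ for all $l$ and $s$}\big\}.
\]
Apply Lemma \ref{lem:ville} along the $\lambda$-path, with $g_j$ the product of the factors in directions other than $l$; this is a martingale by Lemma \ref{lem:path}. Summing over $l$, we get $\EE_\lambda(f; G_\lambda) \geq \frac12 f_\lambda$. Consequently,
\[
	\PP(U) \leq \sum_\lambda \EE(f_\lambda b_\lambda) \leq 2\, \EE\Big(f \sum_\lambda b_\lambda \ind{G_\lambda}\Big).
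\]
On $G_\lambda \cap \{b_\lambda > 0\}$ we have $|\xi_\lambda| \leq C(1 + \log^+ f)$ by \eqref{eq:tele}. So at each point of $\Omega$ the relevant labels are covered by $C (1 + \log^+ f)^{r-1}$ disjoint sets of diameter at most one. The Cauchy--Schwarz inequality gives
\[
	\PP(U)^2 \leq C\, \EE\big(f (1 + \log^+ f)^{r-1}\big) \sum_{\lambda, \lambda'} \EE\big(f b_\lambda b_{\lambda'} ;\, Q_{\lambda, \lambda'}\big),
\]
where
\[
	Q_{\lambda, \lambda'} = G_\lambda \cap G_{\lambda'} \cap \{b_\lambda b_{\lambda'} > 0\} \cap \{|\xi_\lambda - \xi_{\lambda'}| \leq 1\}.
\]
Thus \eqref{eq:goal} will follow once we show that
\begin{equation}
	\label{eq:pairs}
	\sum_{\lambda, \lambda'} \EE\big(f b_\lambda b_{\lambda'} ;\, Q_{\lambda, \lambda'}\big) \leq C\, \PP(U).
\end{equation}
If $\lambda$ and $\lambda'$ are comparable, then $\EE(f b_\lambda b_{\lambda'}) \leq 2 \EE(b_\lambda b_{\lambda'})$, so these pairs contribute at most $2 \EE h^2 \leq C \PP(U)$. For the remaining pairs, $w$ has coordinates of both signs. We set
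\[
	D = \max_l \max\big\{X^\lambda_l(w_l),\, X^{\lambda'}_l(-w_l)\big\} \geq 0,
\]
and for an admissible triple
\[
	\beta(\lambda, \lambda', A) = \tfrac12 X^\lambda_A(\theta) - X^\lambda_A + X^{\lambda'}_A.
\]

\begin{claim}
	\label{clm:1}
	There are constants $\gamma > 0$ and $C$ with the following property. If $\lambda$ and $\lambda'$ are incomparable, then at every point of $Q_{\lambda, \lambda'}$ some admissible triple of the form $(\lambda, \lambda', A)$ or $(\lambda', \lambda, A)$ satisfies $\beta \geq \gamma D - C$.
\end{claim}
\begin{proof}
	There are finitely many ways in which the coordinates of a vector can be ordered, ties included. For each ordering which occurs in $V$, fix once and for all a vector of $V_0$ with this ordering. Let $w'$ be the one corresponding to $w$. Let $A_1 \subsetneq \ldots \subsetneq A_n$ be the non-empty proper sets of the form $\{l : w_l \geq u\}$. Then
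	\[
		w' = \alpha_0 \one + \sum_{i=1}^n \alpha_i \ind{A_i}, \qquad \alpha_1, \ldots, \alpha_n > 0,
	\]
	and the coefficients belong to a finite set depending only on $V$. On $Q_{\lambda, \lambda'}$ we have $|\sum_l w'_l (X^\lambda_l - X^{\lambda'}_l)| \leq |w'|$. By \eqref{eq:tele} we also have $|\sum_l (X^\lambda_l - X^{\lambda'}_l)| \leq \log 2$. Therefore
	\begin{equation}
		\label{eq:label}
		\sum_{i=1}^n \alpha_i \big(X^\lambda_{A_i} - X^{\lambda'}_{A_i}\big) \leq C,
		\qquad
		\big|\big(X^\lambda_{A_i} - X^{\lambda'}_{A_i}\big) - \big(X^{\lambda'}_{A_i^c} - X^\lambda_{A_i^c}\big)\big| \leq \log 2.
	\end{equation}
	For each $i$, either $w$ is positive on $A_i$ or it is negative on $A_i^c$. So at least one of the triples $(\lambda, \lambda', A_i)$ and $(\lambda', \lambda, A_i^c)$ is admissible. Divide the weight $\alpha_i$ equally between the admissible ones, and form the weighted sum of the corresponding values of $\beta$.

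	By \eqref{eq:label}, the last two terms in the definition of $\beta$ contribute at least $-C$ in total. On $G_\lambda \cap G_{\lambda'}$ each first term is at least $-C$, and we show that one of them is at least $\frac12 D - C$. This is clear if $D = 0$. Otherwise, by symmetry, we may suppose that $D = X^\lambda_l(w_l)$ with $w_l > 0$. The set $A = \{j : w_j \geq w_l\}$ is proper because $w$ has a negative coordinate. So it is one of the $A_i$, the triple $(\lambda, \lambda', A)$ is admissible with $\theta = w_l$, and $X^\lambda_A(\theta) \geq D - C$.

	Thus the weighted sum is at least $\frac14 D \min_{i \geq 1} \alpha_i - C$, and the claim follows.
\end{proof}

By Claim \ref{clm:1} and symmetry, the incomparable pairs contribute to \eqref{eq:pairs} at most $2 \sum_A \sum_{k \geq 1} \sum_\lambda R(A, k, \lambda)$, where
\[
	R(A, k, \lambda) = \sum_{\lambda'} \EE\big(f b_\lambda b_{\lambda'} ;\, D \leq k,\ \beta(\lambda, \lambda', A) \geq \gamma k - C\big)
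\]
and $\lambda'$ runs over the indices incomparable with $\lambda$ for which $(\lambda, \lambda', A)$ is admissible. Fix $A$, $k$ and $\lambda$. For $\lambda' \in \Lambda$ let $\chi_{\lambda'}$ be the indicator of the event that $X^\lambda_l(w_l(\lambda, \lambda')) \leq k$ for all $l \notin A$, and put
\[
	Z = \exp X^\lambda_{A^c}, \qquad \Theta = \sup_s \exp X^\lambda_A(s), \qquad Y = \sum_{\lambda' \in \Lambda} b_{\lambda'} \chi_{\lambda'}.
\]
On the event in the definition of $R$ we have $\chi_{\lambda'} = 1$. If moreover $b_\lambda > 0$, then \eqref{eq:tele} gives
\[
	f = f_\lambda \exp\big(X^\lambda_{A^c} + X^{\lambda'}_A + \tfrac12 X^\lambda_A(\theta) - \beta\big)
	\leq C e^{-\gamma k} \exp\big(\tfrac12 X^\lambda_A(\theta)\big) \exp\big(X^\lambda_{A^c} + X^{\lambda'}_A\big).
\]
The function $b_\lambda b_{\lambda'} \chi_{\lambda'} \exp(\frac12 X^\lambda_A(\theta))$ is $\calF_{\lambda(\theta) \vee \lambda'}$-measurable, because $w_l < \theta$ for $l \notin A$. Lemma \ref{lem:mix} therefore removes the term $X^{\lambda'}_A$. Summing over $\lambda'$, we get
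\begin{equation}
	\label{eq:R}
	R(A, k, \lambda) \leq C e^{-\gamma k}\, \EE\big(b_\lambda Z \Theta^{1/2} Y\big).
\end{equation}

It remains to estimate $\Theta$ and $Y$ with respect to the density $Z$. By Lemma \ref{lem:path}, $\EE_\lambda Z = 1$. Apply Lemma \ref{lem:ville} along the $\lambda$-path, with $Z$ in the role of $f$ and with $g_j$ the product of all the factors. We get $\EE_\lambda(Z; \Theta > u) \leq 1/u$, and so
\begin{equation}
	\label{eq:Theta}
	\EE_\lambda\big(Z \Theta^{3/4}\big) \leq 4.
\end{equation}
Next we show that for every $q \in \NN$,
\begin{equation}
	\label{eq:Y}
	\EE_\lambda\big(Z Y^q\big) \leq e^{mk}\, \EE_\lambda h^q.
\end{equation}
Expand $Y^q$ as a sum over $q$-tuples $\lambda^1, \ldots, \lambda^q \in \Lambda$. For a fixed tuple let
\[
	\mu = \lambda \vee \lambda^1 \vee \ldots \vee \lambda^q, \qquad s_l = \max\big\{0, w_l(\lambda, \lambda^1), \ldots, w_l(\lambda, \lambda^q)\big\}.
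\]
If all $\chi_{\lambda^i}$ are equal to one, then $X^\lambda_l(s_l) \leq k$ for $l \notin A$, whence
\[
	Z \leq e^{mk} \exp \sum_{l \notin A} \big(X^\lambda_l - X^\lambda_l(s_l)\big).
\]
The last exponential is the product of the factors of the $\lambda$-path at the walls $(l,j)$ with $l \notin A$ and $j > \mu_l$. Its conditional expectation given $\calF_\mu$ is $1$. This follows from Lemma \ref{lem:path} for the path formed by the distinct points $\pi \vee \mu$, where $\pi$ runs over the $\lambda$-path. Since $b_{\lambda^1} \cdots b_{\lambda^q}$ is $\calF_\mu$-measurable, summing over the tuples proves \eqref{eq:Y}.

Fix an integer $q \geq \max\{3, 2m/\gamma\}$. By H\"older's inequality, \eqref{eq:Theta} and \eqref{eq:Y},
\[
	\EE_\lambda\big(Z \Theta^{1/2} Y\big) \leq \big(\EE_\lambda (Z \Theta^{3/4})\big)^{2/3} \big(\EE_\lambda (Z Y^q)\big)^{1/q} \leq 4 e^{\gamma k/2} \big(1 + \EE_\lambda h^q\big).
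\]
Inserting this in \eqref{eq:R} and using \eqref{eq:moments}, we obtain
\[
	\sum_\lambda R(A, k, \lambda) \leq C e^{-\gamma k/2}\, \EE\big(h + h^{q+1}\big) \leq C e^{-\gamma k/2}\, \PP(U).
\]
Summing over $k$ and $A$ gives \eqref{eq:pairs}, which completes the proof of Theorem \ref{thm:3}.

\section{Applications to differentiation bases}
\label{sec:5}
For a non-empty $\Lambda \subset \RR^m$, let $\calM_\Lambda f(x)$ be the supremum of the averages of $|f|$ over all axis-parallel boxes in $\RR^m$ which contain $x$ and have sides $2^{-\lambda_1}, \ldots, 2^{-\lambda_m}$ for some $\lambda \in \Lambda$. The maximal operator of every translation invariant family of axis-parallel boxes has this form. We say that $\calM_\Lambda$ is of \emph{weak type $L (\log L)^\alpha$} if for all $t > 0$,
\[
	\big|\{\calM_\Lambda f > t\}\big| \leq C \int_{\RR^m} \frac{|f|}{t} \Big(1 + \log^+ \frac{|f|}{t}\Big)^\alpha {\rm d} x.
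\]

\begin{theorem}
	\label{thm:4}
	\begin{enumerate}[(i)]
		\item For every $\Lambda \subset \RR^m$ and $1 < p < \infty$, the norm of $\calM_\Lambda$ on $L^p(\RR^m)$ is comparable to $N_{\lfloor \Lambda \rfloor}(p')$, with constants depending only on $m$. Hence it is comparable to $(p')^r$, where $r = \dim \lfloor \Lambda \rfloor$, with constants depending on $\Lambda$.
		\item If $W_\Lambda(k) \leq C k^\alpha$ for all $k \geq 1$, then $\calM_\Lambda$ is of weak type $L (\log L)^\alpha$.
		\item Let $(a_{li})$ be an $m \times r$ matrix with non-negative entries and no zero row. The maximal operator of the boxes with sides
		\[
			s_1^{a_{l1}} s_2^{a_{l2}} \cdots s_r^{a_{lr}}, \qquad 1 \leq l \leq m,
		\]
		where $s \in (0, \infty)^r$, is of weak type $L (\log L)^{r-1}$. If the matrix has rank $r$, the exponent cannot be lowered.
	\end{enumerate}
\end{theorem}
\begin{proof}
	We use the standard shifted grids. For $\sigma \in \{0, \frac13\}$, the intervals $2^{-j}([0,1) + i + (-1)^j \sigma)$, $i, j \in \ZZ$, form a dyadic system. At level $j$, the endpoints of the two systems are at least $2^{-j}/3$ apart. So every interval of length at most $2^{-j-2}$ lies in an interval of level $j$ of one of the systems.

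	For $\sigma \in \{0, \frac13\}^m$ and $\Gamma \subset \ZZ^m$, let $M^\sigma_\Gamma$ be the maximal operator over the boxes of the corresponding product system with levels in $\Gamma$. For $f \geq 0$ we get
	\[
		2^{-m} M^0_{\lfloor \Lambda \rfloor + \one} f \leq \calM_\Lambda f \leq 8^m \max_\sigma M^\sigma_{\lfloor \Lambda \rfloor - 2 \cdot \one} f.
	\]
	When $\Gamma$ is finite, $M^\sigma_\Gamma$ acts separately on the cubes of a sufficiently coarse level. On each of them it is, after rescaling, the operator of the dyadic filtration with a translate of $\Gamma$ as index set. Thus Theorems \ref{thm:1}--\ref{thm:3} and Remark \ref{rem:sharp} apply, and we pass to infinite $\Gamma$ by monotone convergence.

	The functions $N_\Gamma$ and $W_\Gamma$ are invariant under translations of $\Gamma$, which gives (i). Since $\lfloor \cdot \rfloor$ is monotone, a grid for $\lfloor \Lambda \rfloor$ pulls back to a grid for $\Lambda$. So $W_{\lfloor \Lambda \rfloor} \leq W_\Lambda$, and (ii) follows. In (iii), $\Lambda$ is the column space of the matrix, and the sum of the columns has positive coordinates.
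\end{proof}

We end with three examples.

\begin{remark}
	In the plane, the norm of the maximal operator of any translation invariant family of axis-parallel rectangles is comparable to $1$, to $p'$ or to $(p')^2$.
\end{remark}

\begin{remark}
	Suppose that the sides are positive polynomials of degree at most $d$ in $r$ variables, not necessarily monotone. Choose one parameter value for each occupied cell of a $k$-grid, and move the cuts slightly so that they avoid the chosen points. Distinct cells then give distinct strict sign patterns of at most $mk$ polynomials of degree at most $d$. By Warren's theorem \cite{War} there are at most $C_{m,d,r} k^r$ such patterns. Since $N_{\lfloor \Lambda \rfloor} \leq N_\Lambda$, the norm on $L^p$ is $O((p')^r)$, whatever the value of $m$.
\end{remark}

\begin{remark}
	Let $m \geq 2$ and $\Lambda = \{(u, \phi(u)) : u \in \RR^{m-1}\}$, with $\phi$ non-decreasing in each variable. Group the occupied cells of a $k$-grid according to the diagonal $c' + \ZZ \one$ on which their first $m-1$ coordinates lie. By the monotonicity of $\phi$, each group is a chain. So $W_\Lambda(k) \leq (m-1) k^{m-2}$, and Theorem \ref{thm:4}(ii) gives a new proof of the weak type $L (\log L)^{m-2}$ estimates of C\'ordoba \cite{Cor} and Martikainen \cite{Mar}.
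\end{remark}

\end{document}
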